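\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Periodic groups of area-preserving homeomorphisms]{Periodic groups of area-preserving homeomorphisms of the 2-sphere are locally finite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
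By a classical theorem of Schur, a finitely generated linear group whose elements all have finite order is finite. We prove the same statement for groups of area-preserving homeomorphisms of the 2-sphere, without any smoothness assumption and without any bound on the orders. Together with results of Guelman and Liousse, this settles the Burnside problem for area-preserving homeomorphisms of closed surfaces. The proof rests on the gap between two Floer-theoretic spectral invariants, and on the equality case of the triangle inequality that this gap satisfies.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

A group is \textbf{periodic} when each of its elements has finite order, and \textbf{locally finite} when each of its finitely generated subgroups is finite. Burnside asked whether periodic groups are locally finite. Schur \cite{Schur} proved that this holds for subgroups of $\mathrm{GL}(d,\C)$. It fails in general, even when the orders of the elements are bounded \cite{Golod, NA}.

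Ghys and Farb asked the same question for groups of homeomorphisms of a compact manifold, see \cite{Fisher, HKR}. The answer is affirmative for the circle and for surfaces of genus at least two. For the torus, it is affirmative when the group preserves a probability measure. The 2-sphere is harder, since neither its mapping class group nor rotation vectors give any information. In this paper we treat the area-preserving case on the sphere.

\subsection{Setup and main results}
We equip $S^2$ with the standard area form, scaled to have total area 1. We denote by $\G$ the group of homeomorphisms of $S^2$ that preserve both the area and the orientation.

\begin{thm}
\label{t:Burnside}
Every periodic group of area-preserving homeomorphisms of $S^2$ is locally finite.
\end{thm}

A finite group of homeomorphisms of $S^2$ is topologically conjugate to a subgroup of $\mathrm{O}(3)$, by a theorem of Ker\'ekj\'art\'o and Eilenberg (see \cite{Kolev}). So the same holds for any finitely generated group as in Theorem~\ref{t:Burnside}. Without finite generation, we obtain the following description.

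\begin{thm}
\label{t:classification}
Let $G\subset\G$ be a periodic group. Either $G$ is isomorphic to one of the groups $A_4$, $S_4$, $A_5$, or $G$ preserves a pair of points and the subgroup fixing both of them is isomorphic to a subgroup of $\Q/\Z$.
\end{thm}

\begin{rem}
By the Oxtoby--Ulam theorem \cite{OU}, the area can be replaced by any Borel probability measure without atoms and with full support. Our method does not apply without an invariant measure. It uses a triangle inequality for rotation angles, which fails for M\"obius transformations: the standard generators of the $(2,3,7)$ triangle group have angles $\pi$, $2\pi/3$, $2\pi/7$, and their product is the identity. We make no claim about arbitrary periodic subgroups of $\mathrm{Homeo}(S^2)$.
\end{rem}

Our proof is specific to dimension two, but spectral invariants exist in every dimension.

\begin{quest}
Is every periodic group of Hamiltonian diffeomorphisms of $\C\mathrm{P}^n$, $n\geq2$, locally finite?
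\end{quest}

\subsection{Closed surfaces}
The sphere and its quotient, the projective plane, were the last closed surfaces for which the area-preserving Burnside problem remained open.

\begin{cor}
\label{c:surfaces}
Let $\Sigma$ be a closed connected Riemannian surface. Every finitely generated periodic group of area-preserving homeomorphisms of $\Sigma$ is finite.
\end{cor}

\begin{proof}
If $\Sigma$ is not orientable, each homeomorphism has a unique orientation-preserving lift to the orientation double cover. We may therefore assume that $\Sigma$ is orientable. Guelman and Liousse proved that a finitely generated periodic group of homeomorphisms of $\Sigma$ is finite if $\Sigma$ has genus at least two \cite{GL2}, or if $\Sigma$ is a torus and the group preserves a probability measure \cite{GL1}. In genus zero we apply Theorem~\ref{t:Burnside}, after identifying the normalized area with the standard one.
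\end{proof}

\subsection{Relationship with previous work and organization of the paper}
Several cases of Theorem~\ref{t:Burnside} were known. Guelman and Liousse \cite{GL2} treated groups of $C^1$ diffeomorphisms with a finite orbit, or with even bounded orders. Conejeros \cite{Conejeros} treated groups of area-preserving homeomorphisms with bounded orders that contain an element of even order. Hurtado, Kocsard and Rodr\'iguez Hertz \cite{HKR} treated groups of smooth area-preserving diffeomorphisms with bounded orders. To our knowledge, the case of homeomorphisms with bounded odd orders was open, and the case of unbounded orders was open even for smooth diffeomorphisms. Our proof does not use these results.

The strategy comes from the work of Cristofaro-Gardiner and Mazzucchelli \cite{CGM} on Reeb flows all of whose orbits are closed. They consider the gap between two spectral invariants related by a point constraint, and argue in two steps. When the action spectrum lies in a discrete subgroup of $\R$, a counting argument forces one of the gaps to attain its extremal value. A local argument, in a flow box around a non-periodic point, shows that this cannot happen if such a point exists.

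We apply these two steps to a group instead of a flow. Our gap is the spectral norm on $S^2$, and its values are discrete because the orders are bounded. A displaced disk plays the role of the flow box (Lemma~\ref{l:equality}), and the counting takes place along a coset of a cyclic subgroup (Lemma~\ref{l:involution}). When the orders are unbounded, the count becomes an intermediate value argument in a limit group.

Other ingredients are also borrowed. Entov \cite{Entov} derived inequalities for the eigenvalues of products of unitary matrices from Floer-theoretic methods, and Atallah and Shelukhin \cite{AS} studied the spectral norm of Hamiltonian diffeomorphisms of finite order. The pigeonhole argument with involutions in Proposition~\ref{p:bounded} goes back to Brauer and Fowler \cite{BF}.

Section~\ref{s:background} recalls the spectral norm and extends it to a double cover of $\G$. Section~\ref{s:bounded} treats groups with bounded orders. Section~\ref{s:unbounded} treats the remaining groups and proves Theorems~\ref{t:Burnside} and~\ref{t:classification}. Appendix~\ref{a:conjugacy} contains an area-preserving form of Ker\'ekj\'art\'o's theorem.

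\section{Background on the spectral norm}
\label{s:background}

\subsection{Hamiltonian diffeomorphisms}
We use cylindrical coordinates $(\theta,z)\in\R/\Z\times[-\tfrac12,\tfrac12]$ on $S^2$, in which the area is $\diff\theta\,\diff z$. The \textbf{poles} are the two points where $z=\pm\tfrac12$. We fix the signs so that the Hamiltonian flow of the function $z$ consists of the rotations
\[R_t(\theta,z)=(\theta+t,z).\]
Let $\HH$ be the universal cover of $\Ham(S^2)$. A Hamiltonian $H:[0,1]\times S^2\to\R$ defines an element $\tilde\phi_H\in\HH$, and we set $\tilde R_t:=\tilde\phi_{tz}$. The fundamental group of $\Ham(S^2)$ has order two and is generated by the central element $\eps:=\tilde R_1$. In particular $\tilde R_2=1$. We write
\[\|t\|:=\mathrm{dist}(t,2\Z)\in[0,1],\qquad t\in\R.\]

Floer homology associates to $H$ two spectral invariants $c_+(H)$ and $c_-(H)$, corresponding to the fundamental class and to the class of a point \cite{Schwarz, Oh, EP}. They depend continuously on $H$ and belong to its action spectrum, which has measure zero. Their gap
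\[\gamma(\tilde\phi_H):=c_+(H)-c_-(H)\geq0\]
depends only on $\tilde\phi_H$, and is called the \textbf{spectral norm}. We will use the following properties.
\begin{itemize}
\item[(S1)] $\gamma(1)=0$, $\gamma(x^{-1})=\gamma(x)=\gamma(yxy^{-1})$, and $\gamma(xy)\leq\gamma(x)+\gamma(y)$ for all $x,y\in\HH$.
\item[(S2)] $\gamma(\tilde\phi_H)\leq\int_0^1(\max H_t-\min H_t)\,\diff t$.
\item[(S3)] $\gamma(\tilde R_t)=\|t\|$ for all $t\in\R$. In particular $\gamma(\eps)=1$.
\item[(S4)] If $\tilde\psi\in\HH$ lifts $\psi$, and $K$ is supported in a compact set $D$ with $\psi(D)\cap D=\varnothing$, then $\gamma(\tilde\phi_K\tilde\psi)=\gamma(\tilde\psi)$.
\item[(S5)] For each $\eta>0$, every $\phi\in\Ham(S^2)$ that is sufficiently $C^0$-close to the identity has a lift $\tilde\phi$ with $\gamma(\tilde\phi)<\eta$.
\end{itemize}
Properties (S1) and (S2) are standard, see the references above. Property (S5) is a theorem of Seyfaddini \cite{Seyfaddini}. We recall why the other two hold.

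For (S3), let $0<t<1$. The only 1-periodic orbits of $tz$ are the poles. They are non-degenerate, and a change of capping shifts their degree by a multiple of 4. Hence the Floer complex has one generator in each even degree and none in odd degrees, and $c_\pm(tz)=\pm t/2$. The other values of $t$ follow by continuity, symmetry and 2-periodicity.

Property (S4) is the usual displacement argument, see \cite{Ostrover}. Concatenate a Hamiltonian generating $\tilde\psi$ with $sK$, for $s\in[0,1]$. The fixed points of the resulting map are those of $\psi$, and they lie outside $D$. So the action spectrum does not depend on $s$. Since it has measure zero, $c_+$ and $c_-$ do not depend on $s$ either.

\subsection{Homeomorphisms}
Let $\widehat\HH$ be the completion of $\HH$ for the bi-invariant pseudo-metric $\gamma(x^{-1}y)$, with points at distance zero identified (cf.\ \cite{Humiliere}). It is a group, $\gamma$ extends to it and satisfies (S1), and $\eps$ is a central element of order two.

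Every $f\in\G$ is a uniform limit of a sequence $\phi_j\in\Ham(S^2)$, see \cite{Sikorav}. Then $\phi_j\phi_k^{-1}\to\id$ uniformly as $j,k\to\infty$. By (S5) and $\gamma(\eps)=1$, we can choose lifts $\tilde\phi_j$ that form a Cauchy sequence. Their limit depends only on $f$, up to multiplication by $\eps$. This defines a homomorphism $\G\to\widehat\HH/\langle\eps\rangle$. Pulling back $\widehat\HH$, we obtain a central extension
\[1\longrightarrow\langle\eps\rangle\longrightarrow\widetilde\G\longrightarrow\G\longrightarrow1\]
that contains $\HH$ and carries a function $\gamma$ satisfying (S1).

By construction, each lift $\tilde f\in\widetilde\G$ of $f$ is a $\gamma$-limit of lifts of Hamiltonian diffeomorphisms that converge uniformly to $f$. Displacing a compact set is a $C^0$-open condition. Therefore (S4) holds for all $\tilde\psi\in\widetilde\G$.

Finally, we set
\[\bar\gamma(f):=\min\{\gamma(\tilde f),\gamma(\eps\tilde f)\},\qquad f\in\G.\]
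This function satisfies (S1) on $\G$, and $\bar\gamma(R_t)=\mathrm{dist}(t,\Z)$.

\subsection{Homeomorphisms of finite order}
By Proposition~\ref{p:conjugacy}, an element of $\G$ of order $m$ is conjugate within $\G$ to a rotation of order $m$. In particular, if $m\geq2$, it has exactly two fixed points.

\begin{lem}
\label{l:torsion}
Let $f\in\G$ have order $m$, and let $x\in\widetilde\G$ be a lift of $f$. Then:
\begin{itemize}
\item[$(\mathrm{i})$] $\gamma(x)\in\frac1m\Z$. Moreover, $\gamma(x)=0$ if and only if $x=1$, and $\gamma(x)=\frac12$ if and only if $m=2$.
\item[$(\mathrm{ii})$] $\gamma(\eps x)=1-\gamma(x)$.
\item[$(\mathrm{iii})$] $\gamma(x^n)=\|n\gamma(x)\|$ for all $n\in\Z$.
\end{itemize}
\end{lem}

\begin{proof}
The two lifts of $R_t$ are $\tilde R_t$ and $\tilde R_{t+1}$. Hence $x$ is conjugate in $\widetilde\G$ to $\tilde R_t$, for some rational number $t$ with reduced denominator $m$. All the claims follow from (S1) and (S3).
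\end{proof}

\section{Spectral detection of common fixed points}
\label{s:bounded}

By (S1) and (S2), multiplication by $\tilde R_t$ changes the spectral norm by at most $|t|$. The next lemma describes the equality case. It is our counterpart of \cite[Lemma~3.1]{CGM}.

\begin{lem}
\label{l:equality}
Let $t\neq0$, and let $\tilde h\in\widetilde\G$ be a lift of $h\in\G$. If $h$ does not fix both poles, then
\[\big|\gamma(\tilde R_t\tilde h)-\gamma(\tilde h)\big|<|t|.\]
\end{lem}

\begin{proof}
Choose a pole that is not fixed by $h$, and a closed spherical cap $D$ centered at it with $h(D)\cap D=\varnothing$. Let $\rho:[-\tfrac12,\tfrac12]\to\R$ be a smooth function such that $\rho(z)=tz$ outside $D$, and whose derivative takes values between $0$ and $t$ and is not identically equal to $t$. Then
\[\max\rho-\min\rho<|t|.\]
The Hamiltonians $H:=\rho(z)$ and $K:=tz-\rho(z)$ commute, so $\tilde R_t=\tilde\phi_H\tilde\phi_K$. Moreover, $K$ is supported in $D$. By (S1), (S2) and (S4),
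\[\gamma(\tilde R_t\tilde h)\leq\gamma(\tilde\phi_H)+\gamma(\tilde\phi_K\tilde h)=\gamma(\tilde\phi_H)+\gamma(\tilde h)<|t|+\gamma(\tilde h).\]
The homeomorphism $R_th$ does not fix both poles either. Applying the same inequality to $-t$ and $\tilde R_t\tilde h$ gives $\gamma(\tilde h)<|t|+\gamma(\tilde R_t\tilde h)$.
\end{proof}

We now combine this with the discreteness of the values of $\gamma$.

\begin{lem}
\label{l:involution}
Let $G\subset\G$ be a group that contains $R_{1/N}$ and whose elements have order at most $N$, where $N\geq2$. If $h\in G$ does not fix both poles, then $R_{n/N}h$ has order two for some $n\in\Z$.
\end{lem}

\begin{proof}
Fix a lift $\tilde h$, and set
\[a_n:=\gamma(\tilde R_{n/N}\tilde h)-\tfrac12,\qquad n=0,\dots,N.\]
Since $\tilde R_1=\eps$, Lemma~\ref{l:torsion}(ii) gives $a_N=-a_0$. By Lemma~\ref{l:equality}, $|a_{n+1}-a_n|<1/N$ for all $n$. Hence $|a_n|<1/(2N)$ for some $n$.

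Let $m\leq N$ be the order of $R_{n/N}h$. By Lemma~\ref{l:torsion}(i), $a_n$ is an integer multiple of $1/(2m)\geq1/(2N)$. So $a_n=0$, and the same lemma gives $m=2$.
\end{proof}

It remains to understand the elements that fix both poles. The mean rotation number around the poles is not available, since a homeomorphism may twist arbitrarily fast near them. We use the spectral norm on branched covers instead.

\begin{lem}
\label{l:axis}
A periodic group $A\subset\G$ that fixes two distinct points is isomorphic to a subgroup of $\Q/\Z$.
\end{lem}

\begin{proof}
After a conjugation in $\G$, the two points are the poles. The universal cover of their complement is the strip $\R\times(-\tfrac12,\tfrac12)$, and we denote by $\tau_s$ its horizontal translation by $s$. Every lift $\hat f$ of an element $f\in\G$ that fixes both poles commutes with $\tau_1$.

For each $m\in\N$, such a lift descends to the annulus $\R/m\Z\times(-\tfrac12,\tfrac12)$. We identify this annulus with the complement of the poles by means of $(\theta,z)\mapsto(\theta/m,z)$, and obtain an element $\pi_m(\hat f)\in\G$. The map $\pi_m$ is a homomorphism, and $\pi_m(\tau_s)=R_{s/m}$.

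Let $\hat A$ be the group of all lifts of elements of $A$. If $\hat g\in\hat A$ lifts an element $g$ of order $n$, then $\hat g^n=\tau_j$ for some $j\in\Z$, and we set $r(\hat g):=j/n$. Note that $r(\tau_k\hat g)=r(\hat g)+k$ for $k\in\Z$.

By Proposition~\ref{p:conjugacy}, $g=fR_sf^{-1}$ for some $f\in\G$ and $s\in\Q$. We can assume that $f$ fixes both poles. Indeed, this is clear if $g=\id$. Otherwise $f$ permutes the poles, and if necessary we compose it with a half-turn around a horizontal axis. Lifting the conjugacy, we find
\begin{equation}
\label{e:lifted}
\hat g=\hat f\,\tau_{r(\hat g)}\,\hat f^{-1}.
\end{equation}
Consequently $\bar\gamma(\pi_m(\hat g))=|r(\hat g)|/m$ for all large $m$. The triangle inequality for $\bar\gamma$ now gives
\[|r(\hat g\hat h)|\leq|r(\hat g)|+|r(\hat h)|,\qquad\forall\,\hat g,\hat h\in\hat A.\]

Replace $\hat g$ and $\hat h$ by $\tau_k\hat g$ and $\tau_k\hat h$. For large positive $k$ we obtain $r(\hat g\hat h)\leq r(\hat g)+r(\hat h)$, and for large negative $k$ the opposite inequality. Thus $r$ is a homomorphism, and it descends to a homomorphism $A\to\Q/\Z$. The latter is injective by~\eqref{e:lifted}.
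\end{proof}

\begin{prop}
\label{p:bounded}
A periodic group $G\subset\G$ whose elements have bounded orders is finite.
\end{prop}

\begin{proof}
Let $N$ be the largest order of an element of $G$. We may assume that $N\geq2$ and, by Proposition~\ref{p:conjugacy}, that $R:=R_{1/N}$ belongs to $G$.

For $u\in G\setminus\{\id\}$, let $G_u\subset G$ be the subgroup that preserves the two-point set $\fix(u)$. By Lemma~\ref{l:axis}, $G_u$ has a subgroup of index at most two that embeds in $\Q/\Z$. Since the orders are bounded, $G_u$ is finite.

Assume that $G$ is infinite, and fix distinct elements $g_0,\dots,g_N\in G$. Let $y\in G$ lie outside the finite set $g_0^{-1}G_R\cup\dots\cup g_N^{-1}G_R$. By Lemma~\ref{l:involution}, for each $i$ there is $n_i\in\{0,\dots,N-1\}$ such that $R^{n_i}g_iy$ has order two. Two of these $N+1$ exponents coincide, say $n_i=n_j=n$ with $i\neq j$. Consider the involutions $s:=R^ng_iy$ and $s':=R^ng_jy$, and their product
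\[u:=ss'=s(s')^{-1}=R^ng_ig_j^{-1}R^{-n}\neq\id.\]
We have $sus^{-1}=s's=u^{-1}$, so $s$ preserves $\fix(u)$. In other words,
\[y\in g_i^{-1}R^{-n}G_u.\]
The right-hand side is a finite set that depends only on the triple $(i,j,n)$. There are finitely many such triples, so there are finitely many possibilities for $y$. This is a contradiction.
\end{proof}

\section{Periodic groups with unbounded orders}
\label{s:unbounded}

\subsection{The limit group}
Let $G\subset\G$ be a periodic group with elements of arbitrarily large order, and let $\Gamma\subset\widetilde\G$ be its preimage. The group $\Gamma$ is periodic. By Lemma~\ref{l:torsion}, the function $\gamma:\Gamma\to[0,1]$ vanishes only at the identity and satisfies
\begin{equation}
\label{e:rules}
\gamma(\eps x)=1-\gamma(x),\qquad\gamma(x^n)=\|n\gamma(x)\|,\qquad\forall n\in\Z.
\end{equation}

Fix a non-principal ultrafilter on $\N$. For a sequence $x=(x_k)\in\Gamma^\N$, let $\gamma(x)$ be the limit of $\gamma(x_k)$ along the ultrafilter. By (S1), the sequences with $\gamma(x)=0$ form a normal subgroup, and we denote by $K$ the quotient group. The function $\gamma$ descends to $K$, vanishes only at the identity, and satisfies (S1) and~\eqref{e:rules}. It defines a bi-invariant metric, which makes $K$ a topological group. The constant sequences embed $\Gamma$ in $K$, and $\eps$ is central in $K$.

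By~\eqref{e:rules}, $\gamma(x)=1$ if and only if $x=\eps$. It also follows from~\eqref{e:rules} that
\begin{equation}
\label{e:squares}
x^2=1\iff x\in\{1,\eps\},\qquad\qquad x^2=\eps\iff\gamma(x)=\tfrac12.
\end{equation}
We set
\[J:=\{w\in K\mid w^2=\eps\}=\{w\in K\mid\gamma(w)=\tfrac12\}.\]
Each $w\in J$ satisfies $w^{-1}=\eps w$. Hence, for $v,w\in J$,
\begin{equation}
\label{e:anticommute}
vw\in J\iff wv=\eps vw.
\end{equation}
In this case we say that $v$ and $w$ anticommute.

An element of $G$ of order $m$ has a power that is conjugate to $R_{1/m}$. So there are $x_k\in\Gamma$ such that $\alpha_k:=\gamma(x_k)$ is positive and tends to zero. For $t\in\R$, let $g_t\in K$ be the class of the sequence $\big(x_k^{\lfloor t/\alpha_k\rfloor}\big)$. The integers $\lfloor s/\alpha_k\rfloor+\lfloor t/\alpha_k\rfloor$ and $\lfloor(s+t)/\alpha_k\rfloor$ differ by at most one. Together with~\eqref{e:rules}, this gives
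\[g_sg_t=g_{s+t},\qquad\gamma(g_t)=\|t\|.\]
Thus $T:=\{g_t\mid t\in\R\}$ is a compact subgroup of $K$, and $g_1=\eps$. We set $i:=g_{1/2}$, so that $T\cap J=\{i,\eps i\}$.

\begin{lem}
\label{l:centralizer}
We have $K=TJ$, and the centralizer of $i$ in $K$ is $T$.
\end{lem}

\begin{proof}
Let $x\in K$. The continuous function $t\mapsto\gamma(g_tx)$ takes the values $\gamma(x)$ and $1-\gamma(x)$ at $t=0$ and $t=1$. Hence $w:=g_tx$ belongs to $J$ for some $t$, which proves the first claim.

If $x$ commutes with $i$, so does $w$, and $(iw)^2=\eps^2=1$. By~\eqref{e:squares}, $iw\in\{1,\eps\}$. Therefore $w$ and $x$ belong to $T$. The opposite inclusion holds because $T$ is abelian.
\end{proof}

\subsection{Compactness}
The next argument imitates the decomposition of $\mathrm{SU}(2)$ by Euler angles.

\begin{lem}
\label{l:compact}
The group $K$ is compact.
\end{lem}

\begin{proof}
If every conjugate of $i$ belongs to $\{i,\eps i\}$, then the centralizer $T$ of $i$ has index at most two, and $K$ is compact. Assume instead that $i':=yiy^{-1}\notin\{i,\eps i\}$ for some $y\in K$. Then $i'\in J\setminus T$, so $i'$ does not commute with $i$ by Lemma~\ref{l:centralizer}.

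We first construct a conjugate of $i$ that anticommutes with $i$. Consider the continuous paths
\[v_s:=(yg_sy^{-1})\,i\,(yg_sy^{-1})^{-1}\in J,\qquad u_s:=v_si^{-1}.\]
We have $u_0=1$ and $u_{1/2}=i'i(i')^{-1}i^{-1}\neq1$. Hence there are $s\in(0,\tfrac12]$ and $n\in\N$ such that $u:=u_s$ satisfies $\gamma(u)=1/(4n)$. By~\eqref{e:rules}, $u^{2n}\in J$. Since $i$ and $v_s$ belong to $J$,
\[iui^{-1}=iv_si^{-2}=\eps iv_s=iv_s^{-1}=u^{-1}.\]
Therefore the element $j:=u^niu^{-n}=u^{2n}i$ satisfies
\[iji^{-1}=u^{-2n}i=\eps j.\]
By Lemma~\ref{l:centralizer}, the centralizer of $j$ is the compact subgroup $T':=u^nTu^{-n}$.

Now let $w\in J$, and set $w_t:=g_twg_{-t}\in J$. By the conjugation invariance of $\gamma$,
\[\gamma(jw_{1/2})=\gamma(jiwi^{-1})=\gamma(i^{-1}jiw)=\gamma(\eps jw)=1-\gamma(jw_0).\]
So $jw_t\in J$ for some $t\in[0,\tfrac12]$. By~\eqref{e:anticommute}, $w_t$ anticommutes with $j$. Since $i$ does too, the product $iw_t$ commutes with $j$, and hence belongs to $T'$. This shows that $w\in g_{-t}i^{-1}T'g_t\subset TT'T$.

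Lemma~\ref{l:centralizer} now gives $K=TJ=TT'T$. So $K$ is a continuous image of the compact space $T\times T'\times T$.
\end{proof}

\begin{prop}
\label{p:unbounded}
A periodic group $G\subset\G$ with elements of arbitrarily large order is locally finite.
\end{prop}

\begin{proof}
By Lemma~\ref{l:compact} and the Peter--Weyl theorem, the finite-dimensional continuous unitary representations of $K$ separate points. The set $\{\gamma\geq\frac12\}\subset K$ is compact and does not contain the identity. Taking a finite direct sum, we obtain a representation $K\to\mathrm{U}(d)$ whose kernel is contained in $\{\gamma<\frac12\}$.

By~\eqref{e:rules}, every non-trivial element of $K$ has a power in $\{\gamma\geq\frac12\}$. So this representation is faithful, and $\Gamma$ is isomorphic to a periodic subgroup of $\mathrm{U}(d)$. By Schur's theorem \cite{Schur}, $\Gamma$ is locally finite, and so is its quotient $G$.
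\end{proof}

\subsection{Classification of periodic groups}

\begin{proof}[Proof of Theorem~\ref{t:Burnside}]
Let $G$ be a finitely generated periodic group of area-preserving homeomorphisms of $S^2$. The subgroup $G\cap\G$ has index at most two, and so it is finitely generated. It is finite by Proposition~\ref{p:bounded} if its orders are bounded, and by Proposition~\ref{p:unbounded} otherwise. Hence $G$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:classification}]
If $G$ is finite, it is topologically conjugate to a finite subgroup of $\mathrm{SO}(3)$, and the claim follows from the list of these subgroups.

Assume that $G$ is infinite. By Theorem~\ref{t:Burnside}, it contains a finite subgroup $F$ with more than 60 elements. This subgroup is cyclic or dihedral, and so it contains an element $g$ of order greater than two. For each $h\in G$, the group generated by $F$ and $h$ is again finite with more than 60 elements, and hence cyclic or dihedral. In such a group, every element of order greater than two generates a normal subgroup. Therefore $h$ preserves the two-point set $\fix(g)$, and we conclude by Lemma~\ref{l:axis}.
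\end{proof}

\appendix

\section{Area-preserving conjugacy to a rotation}
\label{a:conjugacy}

A theorem of Brouwer, Ker\'ekj\'art\'o and Eilenberg states that an orientation-preserving homeomorphism of $S^2$ of finite order is topologically conjugate to a rotation, see \cite{CK}. We needed the conjugacy to preserve the area. This refinement is presumably well known, and follows from the Oxtoby--Ulam theorem \cite{OU}: any two Borel probability measures on $S^2$ without atoms and with full support are related by a homeomorphism.

\begin{prop}
\label{p:conjugacy}
If $f\in\G$ has order $m$, there are $h\in\G$ and an integer $j$ coprime to $m$ such that $f=hR_{j/m}h^{-1}$.
\end{prop}

\begin{proof}
Write $f=h_0Rh_0^{-1}$, where $h_0$ is a homeomorphism and $R=R_{j/m}$ with $j$ coprime to $m$. The reflection $(\theta,z)\mapsto(\theta,-z)$ commutes with $R$, so we can assume that $h_0$ preserves the orientation. Let $\lambda$ be the area measure. The measure $\mu:=(h_0^{-1})_*\lambda$ is $R$-invariant, has no atoms, and has full support.

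The map $q(\theta,z):=(m\theta,z)$ is the quotient map for the group generated by $R$, and $q_*\lambda=\lambda$. By the Oxtoby--Ulam theorem, there is a homeomorphism $k$ of $S^2$ with $k_*\lambda=q_*\mu$. After precomposing it with an area-preserving homeomorphism, we can assume that $k$ preserves the orientation and fixes both poles.

Then $k$ lifts under $q$ to an orientation-preserving homeomorphism $k'$ that commutes with $R$. The measures $k'_*\lambda$ and $\mu$ are $R$-invariant and have the same image under $q$, so they are equal. Hence $h:=h_0k'$ belongs to $\G$ and satisfies $f=hRh^{-1}$.
\end{proof}

\end{document}
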